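# The z-measures and the Schramm–Loewner evolution: stick-breaking for every Jack parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** The z-measures on the Thoma simplex govern harmonic analysis on the infinite symmetric group. We construct them from a sequence of independent conformal maps, for every Jack parameter $\theta>0$ and all $z,z'$ in the principal and complementary series. The maps solve a Loewner equation driven by Wright–Fisher diffusions. The two families of Thoma parameters are, jointly, boundary points reached by evolutions of SLE type with $\kappa=4/\theta$ and $\kappa=4\theta$. For $\theta=1$ this realizes the Whittaker determinantal process. As an application, we approximate the logarithms of the Thoma parameters almost surely by explicit sums of independent exponential variables. This gives their rate of decay and a functional central limit theorem.

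**Contents**

Introduction
1. General structure of the z-measures
2. Loewner chains driven by Wright–Fisher diffusions
3. Construction of the processes
4. Asymptotics at the origin

References

## Introduction

The purpose of this paper is to build the z-measures out of independent random elements. The main result is an exact construction of the joint law of all Thoma parameters, valid for every value of the Jack parameter.

We start with the definition. Fix $\theta>0$. The *content* of a box $\square=(i,j)$ is $c(\square)=(j-1)-(i-1)\theta$. For complex $z,z'$ put
$$q(c)=(z+c)(z'+c),\qquad a=z+z',\qquad t=zz'/\theta .$$
We assume throughout that $q(c(\square))>0$ for all boxes. By [BO2, Proposition 1.2] this leaves two cases:

1. $z'=\bar z$, and no $z+c(\square)$ vanishes (principal series);
2. $\theta$ is rational, and $z,z'$ lie strictly between two consecutive points of $\mathbb Z+\theta\mathbb Z$ (complementary series).

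The formula
$$P^{(n)}(\lambda)=\frac{n!}{(t)_n}\prod_{(i,j)\in\lambda}\frac{q(c(i,j))}{\bigl(\lambda_i-j+\theta(\lambda'_j-i)+1\bigr)\bigl(\lambda_i-j+\theta(\lambda'_j-i)+\theta\bigr)}$$
defines a probability measure on Young diagrams with $n$ boxes [Ke]. As $n\to\infty$, the row and column lengths divided by $n$ converge in law to a random point of the Thoma simplex
$$\Omega=\Bigl\{\alpha_1\ge\alpha_2\ge\dots\ge0,\quad\beta_1\ge\beta_2\ge\dots\ge0,\quad\sum(\alpha_i+\beta_i)\le1\Bigr\},$$
see [KOO] and [BO2, Theorem 1.6]. The limit law $P$ is the *z-measure*. Multiplying all coordinates by an independent gamma variable $\delta$ of shape $t$ gives the *lifted* z-measure $\widetilde P$.

For $\theta=1$ these measures arose as the spectral measures of the generalized regular representations of the infinite symmetric group [KOV], [O]. Borodin [B] computed their correlation functions and showed that the lifted $\alpha_i$ form a determinantal process with the Whittaker kernel. In general $2\theta$ plays the role of the parameter $\beta$ of random matrix theory. Correlation functions were found for integer $\theta$ in [BO2] and for $\theta=1/2$ in [St]. The authors of [BO2] point out that a direct computation of the joint distribution of the coordinates is very hard.

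Two degenerations are much better understood, because they can be assembled from independent variables. The Poisson–Dirichlet distribution ($\theta\to0$) comes from stick-breaking [Ki]. The Laguerre ensemble ($z=N\theta$) has a bidiagonal model [DE]. We know of no such construction for the principal or complementary series, even for $\theta=1$.

Our construction uses the differential equation
$$\frac{dx}{ds}=\frac{x(1-x)}{1-v_sx},\qquad x\in(-\infty,1).$$
The driving function $v_s\in[0,1]$, $s\in\mathbb R$, is a concatenation of independent Wright–Fisher paths, each joining the two ends of $[0,1]$. Label a solution by $\lim_{s\to-\infty}e^{-s}x_s$. The labels of the solutions that survive until time $s$ form a shrinking interval around $0$. We prove (Theorem 3.2.1) that *the right end of this interval, recorded after certain pieces of $v$, gives $\alpha_1,\alpha_2,\dots$, and the left end, recorded after certain other pieces, gives $-\theta\beta_1,-\theta\beta_2,\dots$, with joint law exactly $\widetilde P$.* So a stick is again broken repeatedly, but after each break the remainder is rescaled by a random conformal map instead of a linear one.

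Several ideas come from earlier work. The equation is a form of Schramm's evolution [S]. The martingale of Section 2.3 is a version, with infinitely many points, of the Coulomb gas martingales of [SW], and our two kinds of particles are the two screening charges of [DF]. For finitely many points, relations between SLE, $\beta$-ensembles, Euler integrals and boundary hitting points appear in [C], [D1], [D2]. Hypergeometric drifts appear in [Z], [Q]. Deleting rows while shifting $z,z'$ is used in [BO2]. Analogues of Theorem 1.3.1 are known for the gamma process [TVY] and for determinantal processes [Bu].

The plan of the paper is as follows.

Chapter 1 uses only the formula for $P^{(n)}$. We describe what happens when an extreme particle is removed, and deduce that the z-measures are quasi-invariant under diffeomorphisms, with an explicit density.

Chapter 2 is the core of the paper. Along the Loewner flow this density produces a martingale. As a result, one piece of the driving function splits off one particle and leaves an independent configuration of the same kind.

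In Chapter 3 we iterate this step and prove the main theorem. The starred Section 3.3 is commentary and is not used in the proofs.

Chapter 4 contains applications. We show that $-\log\alpha_k$ is a sum of independent exponential variables, one for each box of the first $k$ rows, up to an error $O(\log k)$. The resulting decay rate depends on the denominator of $\theta$.

## 1. General structure of the z-measures

### 1.1. The growth process

We use three known facts.

(a) Put $P_\xi(\lambda)=(1-\xi)^t\frac{(t)_n}{n!}\xi^nP^{(n)}(\lambda)$, where $n=|\lambda|$. As $\varepsilon=1-\xi\to0$, the vector $(\varepsilon\lambda_i;\varepsilon\lambda'_j;\varepsilon|\lambda|)$ converges in law, in the product topology, to $(\alpha;\beta;\delta)$ under $\widetilde P$. This follows from the definition of $P$ and the gamma limit of the negative binomial law.

(b) Transposing diagrams, or exchanging $\alpha$ and $\beta$, replaces $(z,z',\theta)$ by the *dual parameters* $(-z/\theta,-z'/\theta,1/\theta)$. It does not change $t$.

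(c) (Kerov [Ke].) Write $c=c(\square)$ and expand
$$R_\lambda(u)=\frac1u\prod_{\square\in\lambda}\frac{(u-c)(u-c-1+\theta)}{(u-c-1)(u-c+\theta)}=\sum_{\square\text{ addable}}\frac{\pi_\lambda(\square)}{u-c}.$$
Then $\pi_\lambda$ is a probability distribution under which the content has mean $0$ and variance $\theta|\lambda|$. Adding a box with probability $q(c)\pi_\lambda(\square)/(\theta(t+n))$ takes $P^{(n)}$ to $P^{(n+1)}$.

**Proposition 1.1.1.** *With $\widetilde P$-probability one,*
$$\alpha_1>0,\qquad\beta_1>0,\qquad\sum(\alpha_i+\beta_i)=\delta,\qquad\sum(\sqrt{\alpha_i}+\sqrt{\beta_i})<\infty .$$

*Proof.* Let $\lambda(s)$ start from the empty diagram and acquire a box at rate $\theta^{-1}q(c)\pi_\lambda(\square)$. The total rate is $t+|\lambda|$, so $\lambda(s)$ has law $P_\xi$ with $1-\xi=e^{-s}$.

Let $\bar\lambda$ be $\lambda$ without its first row, and let $L=\lambda_1$. The product over the first row telescopes:
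$$R_\lambda(u)=\frac{u-L+\theta}{u-L}\,R_{\bar\lambda}(u+\theta).\tag{1.1}$$
By Jensen's inequality, $\pi_\lambda(1,L+1)=\theta R_{\bar\lambda}(L+\theta)\ge\theta/(L+\theta)$. Hence $\lambda_1(s)$ dominates a pure birth process with the positive rates $q(L)/(L+\theta)=L+O(1)$. The time this process needs to reach $L$, minus $\log L$, converges almost surely. So $\alpha_1>0$, and $\beta_1>0$ by (b).

Formula (1.1) also shows that deleting the first row can only increase $\pi_\lambda(\square)$ for a box in another row. The same holds for columns.

Choose a path of boxes $\square_0=(1,1),\square_1,\dots$ that steps down when the content is positive and right otherwise. Its contents stay in $(-\theta,1]$, so $q/\theta\le C$ along it. Let $\square_n=(k+1,l+1)$, let $\tau_n$ be the time when this box appears, and let $\nu(s)$ be $\lambda(s)$ without its first $k$ rows and $l$ columns.

Each box of the path appears after the previous one, at rate at most $C$. Thus $\mathbb Ee^{-\tau_n}\le(C/(C+1))^{n+1}$. After time $\tau_n$, the monotonicity just noted and (c) show that $|\nu|$ grows at rate at most $C+|\nu|$. Therefore $e^{-s}\mathbb E|\nu(s)|\le(C+1)\mathbb Ee^{-\tau_n}$. By Fatou's lemma,
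$$\mathbb E\Bigl(\delta-\sum_{i\le k}\alpha_i-\sum_{j\le l}\beta_j\Bigr)\le C\Bigl(\frac C{C+1}\Bigr)^n .$$
Since $k,l\le n$, the last two assertions follow. ∎

### 1.2. Removing an extreme particle

We identify $(\alpha,\beta)$ with a configuration $\omega=\{x_i\}$ of charged particles. Those at the points $\alpha_i$ have charge $e=1$, and those at the points $-\theta\beta_j$ have charge $e=-1/\theta$. Then
$$\sum e_ix_i=\delta,\qquad1-\theta e_i^2=(1-\theta)e_i.\tag{1.2}$$
Configurations carry the $\ell^1$ metric. Put
$$D(\omega;v)=\prod_i(1-vx_i)^{e_i}.$$
On $0\le v<1/\alpha_1$ every factor decreases in $v$. Moreover $D^{-\theta}=1+\theta\delta v+\dots$ is a power series with nonnegative coefficients.

It is convenient to work with the infinite measure $\mathcal L=e^{\delta}\widetilde P$. Under it $\delta$ has density $\delta^{t-1}/\Gamma(t)$, and
$$\int\Phi(r\omega)\,r^t\,\mathcal L(d\omega)=\int\Phi\,d\mathcal L,\qquad r>0.\tag{1.3}$$

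**Proposition 1.2.1.** *Write $\omega=\{x\}\cup\bar\omega$, where $x$ is either the rightmost particle $(e=1)$ or the leftmost one $(e=-1/\theta)$. Let $\bar{\mathcal L}$ correspond to the parameters $(z-\theta e,z'-\theta e)$. Then*
$$\mathcal L(d\omega)=\mathrm{const}\cdot|x|^{ea-\theta e^2-1}D(\bar\omega;1/x)^{2\theta e}\,dx\,\bar{\mathcal L}(d\bar\omega),\tag{1.4}$$
*where the right side is restricted to the pairs in which $x$ lies strictly to the right, respectively to the left, of $\bar\omega$.*

*Proof.* By (b) it suffices to take $e=1$. Let $\bar P_\xi$ correspond to $(z-\theta,z'-\theta)$, for which $t$ becomes $t-a+\theta$. Separating the factors of the first row gives, for $L\ge\bar\lambda_1$,
$$P_\xi(\lambda)=\varepsilon^{a-\theta}\xi^L\frac{(z)_L(z')_L}{L!\,(\theta)_L}\cdot\Pi^{-1}\cdot\bar P_\xi(\bar\lambda),$$
$$\Pi=\prod_{\square\in\bar\lambda}\Bigl(1+\frac\theta{L-c(\square)}\Bigr)\Bigl(1+\frac\theta{L-1+\theta-c(\square)}\Bigr)\ge1 .$$
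Regard the first factor as a measure in the variable $x=\varepsilon L$. It converges vaguely on $(0,\infty)$ to $\mathrm{const}\cdot x^{a-\theta-1}e^{-x}dx$.

Suppose that $\varepsilon L\to x$ and that the rescaled $\bar\lambda$ tends to a point with $\bar\alpha_1<x$ and $\bar\delta=\sum(\bar\alpha_i+\bar\beta_i)$. Then all factors of $\Pi$ are uniformly $1+O(\varepsilon)$. In the limit, row $i$ contributes $(1-\bar\alpha_i/x)^{-2\theta}$ and column $j$ contributes $(1+\theta\bar\beta_j/x)^2$. The boxes outside the first $K$ rows and columns contribute a factor that tends to $1$ as $K\to\infty$. Hence $\Pi^{-1}\to D(\bar\omega;1/x)^{2\theta}$.

Thus the bounded densities $\Pi^{-1}1_{\bar\lambda_1\le L}$ converge along all sequences whose limit lies outside a null set of the limiting product measure. This proves (1.4) on $\{\alpha_1>0\}$, which has full measure. ∎

By iteration, there are almost surely infinitely many particles of each kind, and they are distinct.

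### 1.3. Quasi-invariance

Let $g:I\to I'$ be a smooth increasing diffeomorphism of open intervals containing $0$, with $g(0)=0$. Put
$$\psi(x)=\frac{g(x)}{g'(0)\,x},\qquad K(x,y)=g'(0)\,\frac{1/g(x)-1/g(y)}{1/x-1/y}.$$
These extend to smooth positive functions with $\psi(0)=K(x,0)=1$. For $\omega\subset I$ the product
$$J_g(\omega)=g'(0)^t\prod_i\psi(x_i)^{(a+1-\theta)e_i}K(x_i,x_i)\prod_{i\ne j}K(x_i,x_j)^{\theta e_ie_j}$$
converges absolutely, and $J_{g\circ h}(\omega)=J_g(h\omega)J_h(\omega)$.

**Theorem 1.3.1.** *For every measurable $\Phi\ge0$,*
$$\int_{\omega\subset I}\Phi(g\omega)J_g(\omega)\,\mathcal L(d\omega)=\int_{\omega\subset I'}\Phi(\omega)\,\mathcal L(d\omega).$$

*Proof.* We have
$$g'(x)=g'(0)\psi(x)^2K(x,x),\qquad\frac{1-g(y)/g(x)}{1-y/x}=K(x,y)\psi(y).$$
Together with (1.2) these give, in the notation of Proposition 1.2.1,
$$|x|^{ea-\theta e^2-1}D(\bar\omega;1/x)^{2\theta e}J_g(\omega)=g'(x)\,|g(x)|^{ea-\theta e^2-1}D(g\bar\omega;1/g(x))^{2\theta e}\bar J_g(\bar\omega).\tag{1.5}$$
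Here $\bar J$ corresponds to the shifted parameters.

Assume first that $g$ is linear on an interval $U\ni0$. We use induction on the number of particles outside $U$, for all parameters at once. If there are none, the assertion is (1.3). Otherwise one of the two extreme particles lies outside $U$. Formulas (1.4) and (1.5) remove it and reduce the assertion to the induction hypothesis.

For general $g$ take a smooth cutoff $\chi$ equal to $1$ near $0$, and set
$$g_\varepsilon(x)=g(x)-\chi(x/\varepsilon)\bigl(g(x)-g'(0)x\bigr).$$
For small $\varepsilon$ this is a diffeomorphism $I\to I'$ that is linear near $0$. On compact sets $g_\varepsilon'\to g'$ uniformly, and $g''_\varepsilon$ is bounded uniformly in $\varepsilon$. Hence, on compact sets,
$$|\log\psi_\varepsilon(x)|\le C|x|,\qquad|\log K_\varepsilon(x,y)|\le C\min(|x|,|y|)\le C\sqrt{|xy|}.$$
By Proposition 1.1.1, $J_{g_\varepsilon}\to J_g$ almost everywhere. Fatou's lemma, applied to continuous $\Phi$, shows that the image of $J_g\mathcal L$ under $g$ is at most $\mathcal L$. The same inequality for $g^{-1}$, together with $J_{g^{-1}}(g\omega)J_g(\omega)=1$, gives the reverse one. ∎

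### 1.4. The measures $\mu_A$

For $A>0$ define
$$\mu_A(d\omega)=D(\omega;1)^{A-1}\,1_{\alpha_1<1}\,\mathcal L(d\omega),\qquad B=A+a .$$
These measures relate to $\widetilde P$ as the Jacobi ensemble does to the Laguerre ensemble. We write $|\mu_A|$ for the total mass. When it is finite, $\hat\mu_A$ denotes the normalized measure.

**Proposition 1.4.1.** (i) *The mass $|\mu_A|$ is finite for large $A$. As $A\to\infty$, we have $A^t|\mu_A|\to1$, and the law of $A\omega$ under $\hat\mu_A$ tends to $\widetilde P$ in total variation.*

(ii) *The involution $\iota(x)=x/(x-1)$ of $(-\infty,1)$ takes $\mu_A$ to a multiple of the measure $\mu_{B/\theta}$ with the dual parameters. Thus it replaces $(A,B)$ by $(B/\theta,A/\theta)$.*

*Proof.* (i) By (1.3), the image of $A^t\mu_A$ under $\omega\mapsto A\omega$ has density $D(\omega;1/A)^{A-1}1_{\alpha_1<A}$ with respect to $\mathcal L$. This density tends to $e^{-\delta}$. For $A\ge A_0\ge2$ it is at most $(1+\theta\delta/A_0)^{-A_0/(2\theta)}$, which is integrable for large $A_0$.

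(ii) By (b) and (1.3), the map $x\mapsto-x$ takes $\mathcal L$ to a multiple of the dual measure. It multiplies the charges by $-\theta$. For $g=-\iota$ we have $K=1$ and $J_g=D(\omega;1)^{-(a+1-\theta)}$. Since $1-\iota(x)=1/(1-x)$, the dual function $D(\iota\omega;1)$ equals $D(\omega;1)^\theta$. So the dual measure $\mu_{B/\theta}$ pulls back to a multiple of $D(\omega;1)^{B-\theta-(a+1-\theta)}1_{\alpha_1<1}\mathcal L=\mu_A$. ∎

## 2. Loewner chains driven by Wright–Fisher diffusions

### 2.1. The flow

Let $v:[0,T]\to[0,1]$ be piecewise continuous. Consider
$$\dot x=\frac{x(1-x)}{1-v_sx},\qquad x\in(-\infty,1).\tag{2.1}$$
Solutions move away from $0$ and may reach $1$ or $-\infty$ in finite time. Backward in time they always exist.

Let $f_s(x)$ be the initial value of the solution that equals $x$ at time $s$. Then $f_s$ is an increasing analytic diffeomorphism of $(-\infty,1)$ onto an interval $I_s\ni0$, with $|f_s(x)|\le|x|$ and $f_s'(0)=e^{-s}$. Put $g_s=f_s^{-1}$. We call $f=f_T$ the *map of the path* $v$, and write $f(-\infty)$, $f(1)$ for the ends of $I_T$.

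Differentiation shows that along every solution
$$e^{-s}x_s\ \text{ is nonincreasing},\qquad e^{-s}\frac{x_s}{1-x_s}\ \text{ is nondecreasing}.\tag{2.2}$$
It also shows that $\iota$ conjugates the flow driven by $v$ to the flow driven by $1-v$.

### 2.2. Three kinds of driving paths

Let $A>0$ and $B>\theta$. Put $b=B-\theta$ and $b'=1+\theta-A$, so that $b+b'=a+1$. Let $\mathbf P_v$ and $\mathbf E_v$ refer to the Wright–Fisher diffusion on $[0,1]$ started at $v$, with generator
$$\mathcal G=\theta^{-1}\Bigl[v(1-v)\partial_v^2+\bigl(b(1-v)-b'v\bigr)\partial_v\Bigr].$$
If $b'\le0$, we stop it at $1$. Let $\tau_r$ be the hitting time of $r$.

The Gauss function $F(v)={}_2F_1(z,z';b;v)$ solves $\mathcal GF=tF$. Hence
$$\mathbf E_0e^{-t\tau_r}=1/F(r).\tag{2.3}$$
Its Taylor coefficients are positive and of exact order $n^{\theta-A-1}$. So as $v\to1$ it is bounded for $A>\theta$, logarithmic for $A=\theta$, and of order $(1-v)^{A-\theta}$ for $A<\theta$.

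For $b'>0$ the diffusion is reversible with respect to the beta law with parameters $(b,b')$. Its transition density $p_s(v,w)$ with respect to that law is continuous and positive on $[0,1]^2$. We use the classical formula for the Green function of a diffusion [IM]. The two monotone solutions are $F(v)$ and ${}_2F_1(z,z';b';1-v)$. Their Wronskian, multiplied by $v^b(1-v)^{b'}$, is $\Gamma(b)\Gamma(b')/(\Gamma(z)\Gamma(z'))$. Therefore
$$\int_0^\infty e^{-ts}p_s(v,1)\,ds=C(\theta,b,b')\,\Gamma(z)\Gamma(z')F(v).\tag{2.4}$$

**Definition 2.2.1.** Given $z,z',\theta,A$, we define three random paths.

- For $A>\theta$, $B>\theta$, the *idle piece* is the diffusion run from $0$ until $\tau_1$, with its law weighted by $e^{-t\tau_1}$ and normalized.
- For $0<A<1+\theta$, $B>\theta$, the *row piece* is the bridge of the diffusion from $0$ to $1$, whose duration $T$ has density proportional to $e^{-tT}p_T(0,1)$.
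- For $0<B<1+\theta$, $A>1$, the *column piece* is $1-v^*$, where $v^*$ is the row piece for the dual parameters with $B/\theta$ in place of $A$.

We use the standard properties of bridges [FPY]. By (2.4), the law of the row piece is characterized by
$$\mathbb E\bigl[\Phi(v|_{[0,s]});\,s<T\bigr]=\mathbf E_0\bigl[\Phi(v|_{[0,s]})\,e^{-ts}F(v_s)\bigr].\tag{2.5}$$

**Lemma 2.2.2.** *Let $E_n$ be independent exponential variables of mean $1$. The durations of the row, column and idle pieces are distributed, respectively, as*
$$\sum_{n\ge0}\frac{\theta E_n}{q(n)},\qquad\sum_{n\ge0}\frac{\theta E_n}{q(-n\theta)},\qquad\sum_{n\ge0}\frac{\theta E_n}{(b+n)(A-\theta+n)+zz'} .$$
*For the row piece, $\limsup_{s\uparrow T}(1-v_s)/(T-s)=\infty$ almost surely.*

*Proof.* For $u>0$ define $\tilde z,\tilde z'$ by $\tilde z+\tilde z'=a$ and $\tilde z\tilde z'=zz'+\theta u$. Apply (2.4) with $t$ and with $t+u$. For the row piece this gives
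$$\mathbb Ee^{-uT}=\frac{\Gamma(\tilde z)\Gamma(\tilde z')}{\Gamma(z)\Gamma(z')}=\prod_{n\ge0}\frac{q(n)}{q(n)+\theta u}.$$
The column case is dual. For the idle piece argue in the same way from (2.3) and Gauss's formula
$$F(1)=\frac{\Gamma(b)\Gamma(b-a)}{\Gamma(b-z)\Gamma(b-z')}.$$

Near its starting time, the reversed bridge is absolutely continuous with respect to $\mathbf P_1$. Under $\mathbf P_1$ the ratio $(1-v_s)/s$ converges in law to a gamma variable as $s\to0$. The last assertion now follows from Blumenthal's zero–one law. ∎

### 2.3. A martingale

Fix a configuration $\omega\subset(-\infty,1)$ and drive (2.1) by the diffusion. Let $\zeta$ be the first time at which a particle reaches $1$ or $-\infty$. Thus $s<\zeta$ means $\omega\subset I_s$. Let $\zeta_n$ be the minimum of $n$ and the first time at which a particle is outside $(-n,1-1/n)$. For $s<\zeta$ put $\omega_s=g_s\omega$ and
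$$Z_s(\omega)=e^{-ts}\,D(\omega_s;v_s)^{-\theta}\Bigl(\frac{D(\omega_s;1)}{D(\omega;1)}\Bigr)^{A-1}J_{g_s}(\omega).$$

**Proposition 2.3.1.** *The process $Z_{s\wedge\zeta_n}(\omega)$ is a bounded martingale.*

*Proof.* In terms of the current positions of the particles, put
$$u_i=\frac{x_i}{1-vx_i},\qquad S=\sum e_iu_i,\qquad Q=\sum e_iu_i^2 .$$
Up to time $\zeta_n$, each $|u_i|$ is at most a constant depending on $n$ times the initial value of $|x_i|$. So $Z$ is bounded, and Itô's formula can be applied to $\log Z$ term by term.

In the coordinate $y=1/x$, equation (2.1) reads
$$\dot y=\frac{v(1-v)}{y-v}+1-v-y.\tag{2.6}$$
Hence the factors $\psi$ and $K$ in $J_{g_s}$ have logarithmic derivatives $-(1-v)u_i$ and $-v(1-v)u_iu_j$. Using (1.2) we get
$$\begin{aligned}
\partial_s\log J_{g_s}&=t-(a+1-\theta)(1-v)S-v(1-v)\bigl(\theta S^2+(1-\theta)Q\bigr),\\
\partial_s\log D(\omega_s;1)^{A-1}&=-(A-1)S,\\
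\partial_s\log D(\omega_s;v)^{-\theta}&=\theta vS-\theta v(1-v)Q,\\
D^{\theta}\,\mathcal G\,D^{-\theta}&=v(1-v)(\theta S^2+Q)+\bigl(b-(a+1)v\bigr)S .
\end{aligned}$$
In the third line $v$ is held fixed, and in the fourth $\omega_s$ is held fixed. The four lines add up to $t+(b-a+\theta-A)S=t$. This cancels the contribution of $e^{-ts}$, so $Z$ has no drift. ∎

Theorem 1.3.1, applied for each fixed driving path, gives for any stopping time $\tau$ of $v$ and any $\Phi\ge0$
$$\int\mu_A(d\omega)\,\mathbf E_{v_0}\bigl[Z_\tau(\omega)\,\Phi(v|_{[0,\tau]},\omega_\tau);\,\tau<\zeta\bigr]=\mathbf E_{v_0}\Bigl[e^{-t\tau}\!\int\Phi(v|_{[0,\tau]},\omega)\,D(\omega;v_\tau)^{-\theta}\mu_A(d\omega)\Bigr].\tag{2.7}$$

For $v_0=0$ we have $Z_0=1$. The measures $Z_{\zeta_n}\mathbf P_0$ are then consistent, and they define a probability law $\mathbf Q_\omega$ on paths with lifetime $\zeta$. On the event $\{\tau<\zeta\}$ and up to time $\tau$, this law is $Z_\tau\mathbf P_0$.

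**Proposition 2.3.2.** *Let $A>0$, $B>\theta$ and $|\mu_A|<\infty$. Then*
$$\int D(\omega;v)^{-\theta}\,\hat\mu_A(d\omega)=F(v),\qquad0\le v\le1 .$$

*Proof.* Denote the left side by $\Psi(v)$. Take $v_0=0$, $\Phi=1$ and $\tau=\tau_r$ in (2.7). This gives $\Psi(r)\le F(r)$ for $r<1$. So $\Psi$ is a power series that converges on $[0,1)$.

Now let $\tau$ be the exit time from a compact subinterval of $(0,1)$, truncated at a fixed time. While $v$ stays in this subinterval, the vector field (2.1) is uniformly Lipschitz on $(-\infty,1]$ and vanishes at $1$. So for each $\omega$ there is a nonrandom $n$ with $\tau<\zeta_n$. Then (2.7) becomes $\Psi(v_0)=\mathbf E_{v_0}[e^{-t\tau}\Psi(v_\tau)]$.

Hence $\mathcal G\Psi=t\Psi$. As $b>0$, the only power series solution with constant term $1$ is $F$. The case $v=1$ follows by monotone convergence. ∎

### 2.4. Idle steps

**Theorem 2.4.1.** *The measure $\mu_A$ is finite whenever $A>0$ and $B>0$, and*
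$$\frac{|\mu_A|}{|\mu_{A+\theta}|}=\frac{\Gamma(A)\Gamma(A+z+z')}{\Gamma(A+z)\Gamma(A+z')}.\tag{2.8}$$
*Let $A,B>\theta$. Let $f$ be the map of an idle piece, and let $\omega'$ be independent of it, with law $\hat\mu_{A-\theta}$. Then $f(\omega')$ has law $\hat\mu_A$.*

*Proof.* Let $A,B>\theta$, and suppose that $\mu_A$ is finite. Since $\mu_{A-\theta}=D(\omega;1)^{-\theta}\mu_A$, Proposition 2.3.2 gives $|\mu_{A-\theta}|=F(1)|\mu_A|<\infty$. Descending from large $A$, we obtain the finiteness and (2.8).

Take $v_0=0$ and $\tau=\tau_r$ in (2.7). For $\Phi=1$ the right side is $|\mu_A|$, by (2.3). So $\mathbf Q_\omega(\tau_r<\zeta)=1$ for almost all $\omega$. Since $\omega=f_\tau\omega_\tau$, we get for bounded continuous $\Phi$
$$\int\Phi\,d\mu_A=\mathbf E_0\Bigl[e^{-t\tau_r}\int\Phi(f_{\tau_r}\omega)\,D(\omega;r)^{-\theta}\mu_A(d\omega)\Bigr].$$
Let $r\uparrow1$. The measures $D(\omega;r)^{-\theta}\mu_A$ increase to $\mu_{A-\theta}$, and dominated convergence finishes the proof. ∎

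### 2.5. Breaking off a particle

**Theorem 2.5.1.** (i) *Let $0<A<1+\theta$ and $B>\theta$. Let $f$ be the map of a row piece. Let $\omega'$ be independent of it, with the law $\hat\mu_{A+\theta}$ corresponding to $(z-\theta,z'-\theta)$. Then $\{f(1)\}\cup f(\omega')$ has law $\hat\mu_A$.*

(ii) *Let $0<B<1+\theta$ and $A>1$. Let $f$ be the map of a column piece. Let $\omega'$ be independent of it, with the law $\hat\mu_{A-1}$ corresponding to $(z+1,z'+1)$. Then $\{f(-\infty)\}\cup f(\omega')$ has law $\hat\mu_A$.*

*Proof.* Part (ii) follows from (i) by conjugating with $\iota$ and using Proposition 1.4.1(ii).

To prove (i), sample $\omega$ from $\hat\mu_A$ and then the driving path from $\mathbf Q_\omega$. Denote the joint law, and expectation under it, by $\mathbb Q$. Compare (2.7) and Proposition 2.3.2 with (2.5). They show that under $\mathbb Q$ the path is a row piece of duration $\zeta$. In particular, $\zeta<\infty$ and $v_s\to1$ as $s\uparrow\zeta$.

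*Step 1. It is the particle $\alpha_1$ that leaves at time $\zeta$.*

Let $x$ be the current position of the leftmost particle. Then
$$\partial_s\log(1-x)=\frac{|x|}{1+v|x|}\le\min(1/v,\ \theta S).$$
Since $\theta SD^{-\theta}=\partial_vD^{-\theta}$, formula (2.7) gives $\mathbb Q[\theta S_s;\,v_s\le\frac12,\,s<\zeta]\le F'(\frac12)$. So the derivative above is almost surely integrable on bounded time intervals, and $x$ stays bounded. Therefore $g_s(\alpha_1)\to1$ as $s\uparrow\zeta$.

*Step 2. We have $f_\zeta(1)=\alpha_1$.*

Fix $0<\eta<\min(A,b)$. Using $D(\omega;1)\le1-\alpha_1$ and Proposition 2.3.2 for $A-\eta$, we get for $v<1$
$$\int_{1-\alpha_1<\varepsilon(1-v)}D(\omega;v)^{-\theta}\,d\hat\mu_A\le C\varepsilon^\eta(1-v)^\eta\,{}_2F_1(z,z';b-\eta;v)\le C'\varepsilon^\eta F(v).\tag{2.9}$$
The last inequality follows from the behavior at $v=1$ recorded after (2.3).

Fix $x\in(0,1)$. Let $\tau$ be the first time $s$ such that $x\in I_s$ and $1-g_s(x)\le\varepsilon(1-v_s)$. By (2.7) and (2.9),
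$$\mathbb Q(\tau<\zeta,\ \alpha_1>x)\le C'\varepsilon^\eta\,\mathbf E_0\bigl[e^{-t\tau}F(v_\tau)\bigr]\le C'\varepsilon^\eta .$$

Consider the event that $\alpha_1>x$ but $x\notin I_\zeta$. On it, $g_s(x)$ reaches $1$ exactly at time $\zeta$. Its speed is at most $1$, so $1-g_s(x)\le\zeta-s$. By the last assertion of Lemma 2.2.2, $\tau<\zeta$ for every $\varepsilon$. Hence this event has probability zero. Taking all rational $x$ gives $f_\zeta(1)=\alpha_1$.

Write $\omega=\{\alpha_1\}\cup\bar\omega$. By Steps 1 and 2 we have $\bar\omega\subset I_\zeta$, so we may define $\omega'=g_\zeta\bar\omega$.

*Step 3. The law of $\omega'$.*

On $\{\alpha_1<r\}$, let $\rho$ be the first time at which $g_s(\alpha_1)=r$. It depends only on $\alpha_1$ and the path, and $\rho<\zeta$ almost surely under $\mathbb Q$. The joint law of $\omega$ and the path up to time $\rho$ is
$$Z_\rho(\omega)\,1_{\rho<\infty}\,1_{\bar\omega\subset I_\rho}\;\hat\mu_A(d\omega)\,\mathbf P_0 .$$
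Substitute (1.4) and (1.5), and apply Theorem 1.3.1 to the variable $\bar\omega$ alone. Let $\bar\mu$ be the measure $\mu_{A+\theta}$ for $(z-\theta,z'-\theta)$, which is finite by Theorem 2.4.1. We find that, given $\alpha_1$ and $v|_{[0,\rho]}$, the law of $g_\rho\bar\omega$ is proportional to $w\bar\mu$, where
$$w(\cdot)=\frac{D(\cdot\,;1/r)^{2\theta}}{D(\cdot\,;v_\rho)^\theta\,D(\cdot\,;1)^\theta}\;1_{\{\text{all particles}\,<\,r\}} .$$

As $D$ decreases in its second argument, $w\le1$. Let $r\uparrow1$. Then $\rho\uparrow\zeta$ and $v_\rho\to1$, so $w\to1$ pointwise. The conditional law therefore tends to $\bar\mu/|\bar\mu|$ in total variation. At the same time, $g_\rho\bar\omega\to\omega'$ and the stopped path tends to the whole path. So $\omega'$ is independent of the path and has law $\bar\mu/|\bar\mu|$. ∎

## 3. Construction of the processes

### 3.1. The itinerary

The three steps of Chapter 2 act on the parameters as follows.

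| step | conditions | new $(A,B)$ | shift of $z,z'$ |
|---|---|---|---|
| idle | $A>\theta,\ B>\theta$ | $(A-\theta,\,B-\theta)$ | $0$ |
| row | $0<A<1+\theta,\ B>\theta$ | $(A+\theta,\,B-\theta)$ | $-\theta$ |
| column | $0<B<1+\theta,\ A>1$ | $(A-1,\,B+1)$ | $+1$ |

We need an order in which they can be performed forever. Fix $h$ with $\max(1,\theta)<h<1+\theta$. A *state* is a triple $(k,l,m)$ of nonnegative integers. Its parameters are
$$z+l-k\theta,\quad z'+l-k\theta,\quad A=h+m\theta-\sigma,\quad B=h+m\theta+\sigma,\qquad\text{where }\sigma=\tfrac a2+l-k\theta .$$
The rule for leaving a state is:

1. if $m>0$ and $\min(A,B)>\theta$, make an idle step, $m\to m-1$;
2. otherwise, if $\sigma>0$, make a row step, $k\to k+1$;
3. otherwise make a column step, $l\to l+1$.

For all large $m$ the state $(0,0,m)$ is followed by $(0,0,m-1)$. So the rule defines a two-sided sequence of steps that comes from $m=\infty$. We call it the *itinerary*.

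**Lemma 3.1.1.** *Every step of the itinerary satisfies the conditions in the table. From some point on, $m=0$ and $-\theta<\sigma\le1$. There are infinitely many row steps and infinitely many column steps.*

*Proof.* A permitted step keeps $A$ and $B$ positive, so by induction we may assume $A,B>0$.

In case 2 we have $B>h>\theta$ and $A<B$. Moreover, either $A\le\theta$, or $m=0$ and $A<h$. In case 3 we have $A\ge h>1$ and $B\le A$. Moreover, either $B\le\theta$, or $m=0$ and $B\le h$. So the conditions hold.

Row and column steps bring $\sigma$ into $(-\theta,1]$ and keep it there. This forces both kinds to recur. For such $\sigma$ and $m>0$ we have $\min(A,B)>\theta$, so $m$ drops to $0$. ∎

### 3.2. The main theorem

For each step of the itinerary take a piece of the corresponding kind, with the parameters of the current state. Let all pieces be independent.

By Lemma 2.2.2, the idle piece in the state $(0,0,m)$ has a duration with mean $1/m+O(m^{-2})$ and variance $O(m^{-3})$. Lay the pieces end to end on the time axis, and let $s^{(m)}$ be the starting time of that piece. Then $s^{(m)}+\log m$ converges almost surely. Choose the origin of time so that
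$$s^{(m)}+\log(m\theta)\to0 .\tag{3.1}$$

This defines the driving function $v$. For $x<1$, let $(x_u)_{u\le s}$ be the solution of (2.1) with $x_s=x$, and put
$$H_s(x)=\lim_{u\to-\infty}e^{-u}x_u .$$
By (2.2) the limit exists, and
$$e^{-s}x\le H_s(x)\le e^{-s}\frac x{1-x}.\tag{3.2}$$

**Theorem 3.2.1.** *If the $k$th row piece starts at time $s$ and has map $f$, put $\alpha_k=H_s(f(1))$. If the $l$th column piece starts at time $s$ and has map $f$, put $-\theta\beta_l=H_s(f(-\infty))$.*

*Then $(\alpha_1,\alpha_2,\dots;\beta_1,\beta_2,\dots)$ is distributed according to the lifted z-measure $\widetilde P$. After division by $\sum(\alpha_i+\beta_i)$ it is distributed according to the z-measure $P$.*

*Proof.* Fix a large $m$, and let $f^1,f^2,\dots$ be the maps of the successive pieces from time $s^{(m)}$ on. If the $n$th piece is a row piece, mark the point $f^1\circ\dots\circ f^n(1)$. If it is a column piece, mark $f^1\circ\dots\circ f^n(-\infty)$. Let $\omega^{(m)}$ be the set of marked points, and let $A_m=h+m\theta-a/2$.

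Apply Theorems 2.4.1 and 2.5.1 to the first $n$ steps, which Lemma 3.1.1 allows. Suppose that these contain $k$ row steps and $l$ column steps. Then the first $k+l$ marked points have the joint law of the $k$ rightmost and $l$ leftmost particles under $\hat\mu_{A_m}$. Since $k,l\to\infty$ with $n$, the configuration $\omega^{(m)}$ has law $\hat\mu_{A_m}$.

Now let $m\to\infty$. By Proposition 1.4.1(i), the law of $A_m\omega^{(m)}$ tends to $\widetilde P$. By (3.1) we have $A_m\sim e^{-s^{(m)}}$. So each particle of $A_m\omega^{(m)}$ tends almost surely to the corresponding point in the statement. The last assertion follows from Proposition 1.1.1. ∎

### 3.3\*. The connection with SLE

Up to a time-dependent affine change of $y$, equation (2.6) is the chordal Loewner equation, with capacity time $\frac12\int v(1-v)\,ds$. In particular, the maps $f$ extend conformally to the upper half-plane.

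The quadratic variation of the driving function is $2\theta^{-1}v(1-v)\,ds$ on row and idle pieces, and $2\theta v(1-v)\,ds$ on column pieces. The corresponding SLE parameters are
$$\kappa=4/\theta,\qquad\kappa^*=4\theta=16/\kappa .$$
Transposition of Young diagrams thus corresponds to the duality $\kappa\leftrightarrow16/\kappa$.

The symmetric group case $\theta=1$ is the self-dual point $\kappa=4$. Here row and column pieces eventually alternate. The points they mark on the positive half-line form the Whittaker process of [B, Theorem 3.3.4].

## 4. Asymptotics at the origin

### 4.1. One exponential variable for each box

Call the parameters *regular* if $\theta$ is rational or $z$ is not real. In that case $q(c)\ge\varepsilon(1+c^2)$ for all contents $c$, with some $\varepsilon>0$. The only other case is that of irrational $\theta$ and real $z=z'$.

**Theorem 4.1.1.** *Let the parameters be regular. A point with law $P$ or $\widetilde P$ can be coupled with independent exponential variables $E_\square$ of mean $1$ so that, almost surely,*
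$$-\log\alpha_k=\sum_{\square\text{ in rows }1,\dots,k}\frac{\theta E_\square}{q(c(\square))}+O(\log k),$$
$$-\log\beta_k=\sum_{\square\text{ in columns }1,\dots,k}\frac{\theta E_\square}{q(c(\square))}+O(\log k).$$
*Here the rows and columns are those of the infinite quadrant.*

*Proof.* It suffices to treat $\widetilde P$. To a row step in the state $(k,l,m)$ assign the boxes $(k+1,j)$ with $j>l$. To a column step assign the boxes $(i,l+1)$ with $i>k$. Every box is assigned exactly once. By Lemma 2.2.2, after enlarging the probability space, the duration of each such piece is the sum of $\theta E_\square/q(c(\square))$ over its boxes.

Let the $k$th row piece occupy the time interval $[s,s']$, and put $\xi_k=f(1)$. By (2.2) we have $\xi_k\ge e^{s-s'}$. Then (3.2) gives
$$s+\log(1-\xi_k)\le-\log\alpha_k\le s'.\tag{4.1}$$

By Theorem 2.5.1, $\xi_k$ has the law of $\alpha_1$ under the current $\hat\mu_A$. So, for small $\eta>0$,
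$$\mathbb E(1-\xi_k)^{-\eta}\le\frac{|\mu_{A-\eta}|}{|\mu_A|}\le\frac{|\mu_{A-\eta}|}{|\mu_{A-\eta+\theta}|}.$$
By Lemma 3.1.1, the current parameters stay bounded, and $A,B$ stay away from $0$. Thus (2.8) bounds the right side uniformly in $k$. The Borel–Cantelli lemma gives $\log(1-\xi_k)=O(\log k)$. So far regularity has not been used.

For regular parameters the weights $\theta/q(c(\square))$ are bounded. Hence, for any deterministic sets of boxes of total weight $O(\log k)$, the corresponding sums of exponential variables are $O(\log k)$ almost surely. This follows from the exponential Chebyshev inequality and the Borel–Cantelli lemma. In particular, $s'-s=O(\log k)$.

Up to a random constant, $s'$ is the sum over the boxes lying in the first $k$ rows or in the first $l$ columns, where $l=k\theta+O(1)$. Those outside the first $k$ rows have total weight at most
$$C\sum_{i\ge0}\ \sum_{0\le j\le l}\frac1{1+(i+j)^2}=O(\log k).$$
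This proves the first formula.

For a column piece put $\xi^*=\iota(f(-\infty))$. Then (3.2) gives $e^{-s}\xi^*\le\theta\beta_l\le e^{-s}\xi^*/(1-\xi^*)$, and the same argument applies. ∎

### 4.2. The rate of decay and the fluctuations

For regular parameters and $j=1,2$ put
$$m_j=\frac1r\sum_{c\in r^{-1}\mathbb Z}\frac1{q(c)^j}\quad\text{if }\theta=\frac pr\text{ in lowest terms},\qquad m_j=\int_{\mathbb R}\frac{dc}{q(c)^j}\quad\text{if }\theta\notin\mathbb Q .$$
In these two cases, respectively,
$$m_1=\frac{\pi\sin\pi r(z-z')}{(z-z')\sin\pi rz\,\sin\pi rz'},\qquad m_1=\frac\pi{|\operatorname{Im}z|}.$$
The first expression is understood as a limit when $z=z'$.

**Corollary 4.2.1.** *For regular parameters, almost surely,*
$$\alpha_k^{1/k}\to e^{-\theta m_1},\qquad\beta_k^{1/k}\to e^{-m_1}.$$
*Let $a_k$ be the sum of $\theta/q(c(\square))$ over the first $k$ rows. Then the processes*
$$u\mapsto\frac{-\log\alpha_{\lceil nu\rceil}-a_{\lceil nu\rceil}}{\theta\sqrt{m_2n}}$$
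*converge in law to standard Brownian motion. For non-regular parameters, $\alpha_k^{1/k}\to0$ and $\beta_k^{1/k}\to0$ almost surely.*

*Proof.* The row sums in Theorem 4.1.1 are independent and have uniformly bounded moments of every order. The mean ($j=1$) and the variance ($j=2$) of the sum over row $i+1$ equal
$$\theta^j\sum_{n\in\mathbb Z}q(n-i\theta)^{-j}+O(1/i).$$
Modulo $1$, the sequence $i\theta$ is either periodic or equidistributed. So the averages of these quantities over $i$ tend to $\theta^jm_j$. It remains to apply the strong law of large numbers and the invariance principle for independent summands. The statement about $\beta_k$ follows by transposition.

In the non-regular case the first inequality in (4.1) is still available. Eventually $\sigma$ performs an irrational rotation of $(-\theta,1]$. Each piece lasts at least $\theta E_\square/\sigma^2$, where $\square$ is its first box. Since $\sigma^{-2}$ is not integrable, the average duration tends to infinity almost surely. ∎

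**Remark 4.2.2.** For $\theta=1$ the number $1/m_1$ is the constant (2.20) of [B], and the first assertion is the law of large numbers of [BO1]. The rate is not continuous in $\theta$. For fixed $z'=\bar z\notin\mathbb R$, the quantity $m_1$ takes a single value at all irrational $\theta$, and in general a different value at each denominator $r$.

### 4.3. The tail configuration and a gap probability

Let $\theta=p/r$. From some time $s_0$ on, the itinerary is periodic, with $r$ row steps and $p$ column steps in each period. Replace the pieces before $s_0$ by independent pieces that continue this periodic pattern to the left. The recipe of Theorem 3.2.1 then produces two-sided sequences $\hat\alpha_i,\hat\beta_j$, with $i,j\in\mathbb Z$. We number them so that $\hat\alpha_k$ and $\alpha_k$ come from the same piece for large $k$, and likewise for $\beta$.

**Proposition 4.3.1.** *The sequence*
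$$n\mapsto\bigl(\hat\alpha_{nr+i}/\hat\alpha_{nr},\ \hat\beta_{np+j}/\hat\alpha_{nr}\bigr)_{i,j\in\mathbb Z}$$
*is stationary, and it is a factor of an i.i.d. sequence. Almost surely, $\alpha_k/\hat\alpha_k\to1$ and $\beta_k/\hat\beta_k\to1$ exponentially fast.*

*Proof.* The periods of the driving function are i.i.d., and the ratios do not depend on the origin of time. This gives the first assertion.

For large $k$ we have $\alpha_k=H_{s_0}(x_k)$ and $\hat\alpha_k=\hat H_{s_0}(x_k)$ with the same $x_k$. Both maps satisfy (3.2), so the ratio is $1+O(x_k)=1+O(\alpha_k)$. Now apply Corollary 4.2.1. The argument for $\beta_k$ is the same. ∎

Finally, the idle steps determine the probability that all positive particles lie near the origin, including the constant factor.

**Proposition 4.3.2.** *Let $\theta>0$ be arbitrary, and let $z+z'>-1$. As $x\to0$,*
$$\widetilde P(\alpha_1<x)\sim x^{t}\,\lim_{m\to\infty}\,(m\theta)^{-t}\prod_{j=0}^{m-1}\frac{\Gamma(1+j\theta)\,\Gamma(1+z+z'+j\theta)}{\Gamma(1+z+j\theta)\,\Gamma(1+z'+j\theta)} .$$

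*Proof.* By (1.3) the left side equals $x^t\int e^{-x\delta}d\mu_1$, which is asymptotic to $x^t|\mu_1|$. Iterate (2.8) and use $A^t|\mu_A|\to1$. ∎
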